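\documentclass[a4paper]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Function spaces that are not squares]{Pointwise function spaces over
metrisable compacta\\ need not be squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a Cook continuum. We prove that $C_p(K)$ is not homeomorphic to
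$C_p(K)\times C_p(K)$, nor to the square of any other topological space.
More generally, $C_p(K)^m$ is homeomorphic to an $n$th power only when $n$
divides $m$. The same holds for a suitable dendrite $K$. This settles
Arkhangel'ski\u{\i}'s square problem for compact metrisable spaces, the
case left open by Krupski and Marciszewski.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $C_p(X)$ is the set of continuous functions from a Tychonoff
space $X$ to $\R$, regarded as a subspace of $\R^X$. A \emph{compactum} is
a compact metrisable space, $\oplus$ is the topological sum, and $\cong$
stands for homeomorphism. We identify $C_p(X)\times C_p(Y)$ with
$C_p(X\oplus Y)$. A \emph{dendrite} is a locally connected metrisable
continuum containing no simple closed curve. A \emph{Cook continuum} is a
non-degenerate metrisable continuum $M$ such that every continuous map from
a subcontinuum of $M$ into $M$ is either constant or the inclusion. Such
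continua exist by \cite{Cook1967}.

Arkhangel'ski\u{\i} asked whether
\begin{equation}\label{eq:square}
                    C_p(X)\cong C_p(X)\times C_p(X)
\end{equation}
whenever $X$ is infinite and is compact or metrisable, and whether the
homeomorphism can be chosen linear; see \cite{Arkhangelskii1990} and the
survey \cite{Marciszewski2002}. Counterexamples to \eqref{eq:square} are
known in each of the two classes, but they lie outside the intersection.
Krupski and Marciszewski \cite{KrupskiMarciszewski2016} recorded the
compact metrisable case as open and singled out the Cook continuum as a
candidate for a counterexample.

The earlier results are as follows. Non-metrisable compact spaces failing
\eqref{eq:square} were found by Gul'ko \cite{Gulko1990} and by Marciszewski
\cite{Marciszewski1988}. For a Cook continuum $M$, Pol \cite{Pol1995} ruled
out linear homeomorphisms between $C_p(M)$ and its square, and van Mill,
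Pelant, and Pol \cite{vanMillPelantPol2003} ruled out uniform ones. The
first metrisable space failing \eqref{eq:square} was given in
\cite{KrupskiMarciszewski2016}. It is a rigid Bernstein subset of the line,
obtained by transfinite induction. In the positive direction,
\eqref{eq:square} holds, with a linear homeomorphism, for every infinite
zero-dimensional compactum; see \cite{BaarsdeGroot1992}.

We solve the problem by means of a numerical invariant. For compacta
$P\ne\varnothing$ and $K$, let $\mult(P,K)\in\{0,1,\ldots,\infty\}$ be the
supremum of the integers $k\geqslant0$ such that $K$ contains $k$ pairwise
disjoint homeomorphic copies of some non-empty open subset of $P$.

\begin{theoremA}
Let $K$, $L$, and $P\ne\varnothing$ be compacta, let $Z$ be a topological
space, and let $n$ be a positive integer.
\begin{enumerate}
\item[(i)] If $C_p(K)\cong C_p(L)\times Z$, then
$\mult(P,L)\leqslant\mult(P,K)$.
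\item[(ii)] If $C_p(K)\cong Z^n$ and $\mult(P,K)$ is finite, then $n$
divides $\mult(P,K)$.
\end{enumerate}
\end{theoremA}

Every compactum with $\mult(K,K)=1$ therefore fails \eqref{eq:square}.

\begin{corollaryB}
Let $K$ be a Cook continuum or the dendrite of Lemma~\ref{lem:dendrite},
and let $m,n$ be positive integers. Then $C_p(K)^m$ is homeomorphic to the
$n$th power of a topological space if and only if $n$ divides $m$, and
there is no space $Z$ with $C_p(K)^m\cong C_p(K)^{m+1}\times Z$. In
particular, the finite powers of $C_p(K)$ are pairwise non-homeomorphic,
and
\[
                    C_p(K)\not\cong C_p(K)\times C_p(K).
\]
\end{corollaryB}

Since dendrites are planar absolute retracts, \eqref{eq:square} can fail
even for a one-dimensional compact absolute retract in the plane.

Factors cannot be replaced in Theorem~A(i) by continuous images or by
subspaces. Indeed, let $K$ be an uncountable compactum. Restriction to a
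convergent sequence, followed by the map from
\cite[Proposition~5.4]{KrupskiMarciszewski2016}, sends $C_p(K)$
continuously onto $C_p(K)^2$. Moreover, $K\oplus K$ is a continuous image
of a Cantor set lying in $K$, so Dugundji's extension operator yields a
linear embedding of $C_p(K)^2$ into $C_p(K)$.

Our starting point is the argument by which Kania and K\k{a}kol
\cite{KaniaKakol2026} distinguished pointwise from weak topologies, since
extended in \cite{KrupskiMarciszewski2026}. They test a homeomorphism on a
compact, linearly independent family of functionals, record the finite sets
controlling these functionals in countably many compact relations, and
apply Baire's theorem in the parameter space. Such relations go back to
Okunev \cite{Okunev2011} and to Krupski and Marciszewski
\cite{KrupskiMarciszewski2017}; see also \cite{Marciszewski2000}. We follow
this scheme, taking as the test family the evaluations at several disjoint
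copies of $P$, and add two ingredients. Our relations involve two basic
open sets that differ in one coordinate, which makes them single-valued in
that coordinate. We then count the points they link by a form of local
homology.

\section{Preliminaries}

We write $\N$ for the set of positive integers. Dendrites with strong
rigidity properties under embeddings were constructed by Miller
\cite{Miller1932} and by J.~J. and W.~J. Charatonik \cite{Charatonik1996},
and we claim no novelty for the first lemma. We give a direct construction,
in which words are coded along arcs in the spirit of Marcone and Rosendal
\cite{MarconeRosendal2004}. We use two standard facts from
\cite[Chapter~X]{Nadler1992}: an inverse limit of finite trees with
monotone bonding maps is a dendrite, and two distinct points of a dendrite
are joined by exactly one arc.

\begin{lemma}\label{lem:dendrite}
There is a non-degenerate dendrite $T$ with $\mult(T,T)=1$.
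\end{lemma}

\begin{proof}
Let $w_n$ be the palindrome $4\,2\,(1\,2)^n\,4$, and let $(u_n)$ be the
unit vector basis of $\ell_1$. We define segments
$I_n=\{a_n+tu_n:0\leqslant t\leqslant2^{-n}\}$ and trees
$T_n=I_1\cup\dots\cup I_n$, where $a_1=0$ and $a_n\in T_{n-1}$ for $n>1$.
We say that $I_n$ is \emph{attached} at $a_n$. Each $I_n$ is divided into
$2n+6$ consecutive segments, called \emph{blocks}. Starting from $a_n$,
these receive the colours
\[
                          c_n\ 3\ w_n\ 3,
\]
where $c_n\in\{1,2,3,4\}$ and $c_1=1$. Let $J_n$ be the union of the blocks
carrying $w_n$. In the interior of each block we choose a countable dense
set of \emph{nodes}.

The points $a_n$ and colours $c_n$ for $n>1$ are chosen as follows.
Partition $\N\setminus\{1\}$ in advance into infinite sets $M_k$, $k\in\N$,
with $\min M_k>k$. Once $I_k$ is defined, list its nodes as
$(a_n)_{n\in M_k}$ so that a node of colour $j$ occurs exactly $j$ times,
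and put $c_n=5-j$ when $a_n$ has colour $j$. Thus exactly $j$ segments are
attached at a node of colour $j$, and each begins with colour $5-j$.

Let $T$ be the closure of $T_\infty=\bigcup_nT_n$. The projection onto the
first $n$ coordinates retracts $T$ onto $T_n$ and moves points by at most
$2^{-n}$. These projections identify $T$ with the inverse limit of the
trees $T_n$ under the maps collapsing $I_{n+1}$ to $a_{n+1}$. Hence $T$ is
a dendrite.

The open set $B_n=\{x\in T:x(n)>0\}$ contains $I_n\setminus\{a_n\}$ and
every segment attached at a point of $B_n$. It lies within distance
$2^{1-n}$ of $a_n$, which is its only boundary point. As the nodes are
dense, every non-empty open subset of $T$ contains some $B_n$. A point of
$T\setminus T_\infty$ lies in infinitely many $B_n$, so it is an end of
every arc containing it. An arc with both ends in $T_\infty$ lies in some
$T_N$. Consequently, an arc issuing from an interior point $x$ of a block
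begins either along that block or along a segment attached at $x$.

Fix $n$ and an embedding $e\colon B_n\to T$. We first show that $e$
preserves colours. Suppose that an arc $A\subseteq B_n$ lies in the
interior of a block of colour $j$, and that $e(A)$ lies in the interior of
a block of colour $j'$. Take a node $x$ in the interior of $A$. There are
$j+2$ arcs in $B_n$ issuing from $x$ and otherwise disjoint, while at most
$j'+2$ such arcs issue from $e(x)$. Thus $j\leqslant j'$. Now let $I_k$ be
attached at $x$. The arc $e(I_k)$ meets $e(A)$ only at $e(x)$, so it begins
along a segment attached at $e(x)$. The inequality just proved, applied to
a short subarc of $I_k$ near $x$, gives $5-j\leqslant5-j'$. Hence $j=j'$.

The arc $J_n$ lies in the interior of a longer arc in $B_n$, so $e(J_n)$
lies in some $T_N$. It is therefore a finite concatenation of subarcs of
blocks. By the preceding paragraph, their colours spell $w_n$ once
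consecutive repetitions are merged. No two consecutive letters of $w_n$ add
up to $5$, so $e(J_n)$ never turns from a block into a segment attached to
that block, or conversely. Nor can it pass between two segments attached at
the same node. Indeed, as $3$ does not occur in $w_n$, it would then be
confined to their first blocks and have only one colour.

Thus $e(J_n)$ lies in a single $I_k$. It avoids colour $3$ and has more
than one colour, so it lies in $J_k$. Hence $w_n$ occurs in $w_k$ as a
string of consecutive letters. This forces $k=n$, and $e(J_n)$ contains
every block of $J_n$ of colour $1$. Any two copies of $B_n$ in $T$
therefore intersect, which proves the lemma.
\end{proof}

The next two lemmas adapt the familiar proof, by local homology, that
$\R^3$ is not a square. Homology is singular with rational coefficients.
Ranks take values in the one-point compactification
$\{0,1,\ldots,\infty\}$ of the non-negative integers. In this space
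monotone nets converge and, with $0\cdot\infty=0$, addition and
multiplication are continuous.

A \emph{filtered space} is a triple $\mathbf W=(W,\cV,\cN)$, where $W$ is a
topological space and $\cV,\cN$ are filters on $W$ having bases of closed
sets. For closed members $N'\subseteq N$ of $\cN$ and $V'\subseteq V$ of
$\cV$, let $r_q(N,N',V,V')$ be the rank of the map
\begin{equation}\label{eq:inclusion}
       H_q(V',V'\setminus N)\longrightarrow H_q(V,V\setminus N')
\end{equation}
induced by inclusion. The rank of a composition is at most the rank of
either factor. Hence shrinking $V'$ or $N'$ cannot increase $r_q$, and
shrinking $V$ or $N$ cannot decrease it. We may thus define
\[
 \beta_q(\mathbf W)=\lim_N\,\lim_{N'}\,\lim_V\,\lim_{V'}\,r_q(N,N',V,V'),
 \qquad
 \beta(\mathbf W)=\sum_{q\geqslant0}\beta_q(\mathbf W)\,t^q.
\]
Each limit is that of a monotone net directed by reverse inclusion, and can
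be computed along any closed base of the relevant filter. The formal series
$\beta(\mathbf W)$ is preserved by homeomorphisms that carry the two
filters onto their counterparts. Products of filtered spaces are given the
product filters.

\begin{lemma}\label{lem:product}
For any filtered spaces $\mathbf W_1$ and $\mathbf W_2$ we have
$\beta(\mathbf W_1\times\mathbf W_2)=\beta(\mathbf W_1)\beta(\mathbf W_2)$.
\end{lemma}

\begin{proof}
We compute along the bases of closed rectangles. Since $V_i\setminus N_i$
is open in $V_i$, the K\"unneth formula for pairs
\cite[Section~5.3]{Spanier1966} gives a natural isomorphism
\[
 H_*\bigl(V_1\times V_2,(V_1\times V_2)\setminus(N_1\times N_2)\bigr)
 \simeq H_*(V_1,V_1\setminus N_1)\otimes H_*(V_2,V_2\setminus N_2).
\]
Ranks multiply under tensor products, so
$r_q=\sum_{i+j=q}r^{(1)}_ir^{(2)}_j$, where the superscripts refer to the
factors. By continuity of addition and multiplication, this identity passes
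through each of the four limits.
\end{proof}

For a compactum $X$, a finite set $F\subseteq X$, and $\delta>0$, put
\[
 N(F,\delta)=\{f\in C_p(X):\abs{f(x)}\leqslant\delta\text{ for }x\in F\}.
\]
For $A\subseteq X$, let $\cU_A$ be the filter on $C_p(X)$ generated by the
sets $N(F,\delta)$ with $F\subseteq A$.

\begin{lemma}\label{lem:count}
If $C$ and $D$ are disjoint subsets of a compactum $X$, then
\[
 \beta\bigl(C_p(X),\cU_D,\cU_{C\cup D}\bigr)=
 \begin{cases}
  t^{\abs C}&\text{if $C$ is finite},\\
  0&\text{if $C$ is infinite}.
 \end{cases}
\]
\end{lemma}

\begin{proof}
Let $N=N(F,\delta)$ with $F\subseteq C\cup D$, and put $E=F\cap C$. Let
$V=N(G,\eta)$, where $F\cap D\subseteq G\subseteq D$ and
$\eta\leqslant\delta$. A function $f\in V$ lies outside $N$ exactly when
$\abs{f(x)}>\delta$ for some $x\in E$. Restriction to $E$ is therefore a
map of pairs
\begin{equation}\label{eq:restriction}
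 (V,V\setminus N)\longrightarrow
 \bigl(\R^E,\R^E\setminus[-\delta,\delta]^E\bigr).
\end{equation}
For $x\in E$, choose $v_x\in C_p(X)$ equal to $1$ at $x$ and to $0$ at the
other points of $E\cup G$. The map $(s_x)\mapsto\sum_{x\in E}s_xv_x$ is a
right inverse of \eqref{eq:restriction}. The straight-line homotopy from
$f$ to $\sum_{x\in E}f(x)v_x$ stays in $V$ and preserves the values on $E$.
Hence \eqref{eq:restriction} is a homotopy equivalence of pairs. In
particular, $H_*(V,V\setminus N)$ is one-dimensional and concentrated in
degree $\abs E$. This includes the case $E=\varnothing$.

Now let $N'=N(F',\delta')$, where $F\subseteq F'\subseteq C\cup D$ and
$\delta'\leqslant\delta$. For all sufficiently small basic sets
$V'\subseteq V$ in $\cU_D$, the above applies to both pairs in
\eqref{eq:inclusion}. If $C$ is finite, we may assume that $C\subseteq F$.
Then \eqref{eq:inclusion} corresponds to the inclusion of
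$(\R^C,\R^C\setminus[-\delta,\delta]^C)$ in
$(\R^C,\R^C\setminus[-\delta',\delta']^C)$, and is an isomorphism. If $C$
is infinite, we may assume that $\abs{F'\cap C}>\abs{F\cap C}$. The two
pairs then have their homology in different degrees, so
\eqref{eq:inclusion} vanishes for every $q$.
\end{proof}

\section{Proof of the main theorem}

Both parts of Theorem~A concern a homeomorphism
\[
       h=(h_0,h_1,\ldots,h_n)\colon C_p(K)\longrightarrow C_p(L)\times Z^n.
\]
In (i) we have $n=1$. In (ii) we take $L=\varnothing$, so that $C_p(L)$ is
a point. Fix such an $h$ and a point $z_0\in Z$. After composing with a
translation of $C_p(K)$, we have $h(0)=(0,z_0,\ldots,z_0)$.

We first attach supports to arbitrary continuous maps between function
spaces. Let $X$ be a compactum. A \emph{box} in $C_p(X)$ is a set
\[
             U=\{f\in C_p(X):f(x)\in U(x)\text{ for all }x\in X\},
\]
where the $U(x)$ are non-empty open intervals, all but finitely many equal
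to $\R$. The boxes form a base of $C_p(X)$. Two boxes $U,V$ \emph{clash} at
$x$ if $U(x)\cap V(x)=\varnothing$. A continuous function can be prescribed
arbitrarily on a finite set, so $U(x)=\{f(x):f\in U\}$, and two boxes that
clash nowhere intersect.

A continuous function $\varphi\colon C_p(X)\to\R$ \emph{separates} $U$ and
$V$ if $\dist(\varphi(U),\varphi(V))>0$. Let $\supp\varphi$ be the set of
all $x\in X$ such that $\varphi$ separates two boxes which clash at $x$ and
nowhere else. It is classical that $\varphi$ depends on countably many
coordinates; see \cite{Arkhangelskii1992}. We need to know that these
particular coordinates suffice.

\begin{lemma}\label{lem:support}
Every continuous $\varphi\colon C_p(X)\to\R$ is continuous for the topology
of pointwise convergence on $\supp\varphi$.
\end{lemma}

\begin{proof}
We claim that boxes $U,V$ separated by $\varphi$ clash at some point of
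$\supp\varphi$. The set $F$ of points at which they clash is finite, and it
is non-empty because $U\cap V=\varnothing$. We use induction on $\abs F$.
For $\abs F=1$ the claim holds by definition. If $\abs F>1$, fix $x_0\in F$
and define a box $W$ by
\[
 W(x_0)=V(x_0),\qquad
 W(x)=U(x)\quad(x\in F\setminus\{x_0\}),\qquad
 W(x)=U(x)\cap V(x)\quad(x\notin F).
\]
By continuity there is a box $W'\subseteq W$ with
$\diam\varphi(W')<\dist(\varphi(U),\varphi(V))$. The triangle inequality
shows that $\varphi$ separates $W'$ from at least one of $U$ and $V$. But
$W'$ clashes with $U$ exactly at $x_0$, and with $V$ exactly on
$F\setminus\{x_0\}$. In either case the induction hypothesis gives a point
of $F\cap\supp\varphi$.

Given $f\in C_p(X)$ and $\varepsilon>0$, take a box $U\ni f$ on which
$\abs{\varphi-\varphi(f)}\leqslant\varepsilon$. The functions $g$ with
$g(x)\in U(x)$ for all $x\in\supp\varphi$ form a neighbourhood of $f$ in
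the topology in question. If one of them satisfied
$\abs{\varphi(g)-\varphi(f)}>\varepsilon$, then $\varphi$ would separate
$U$ from a small box $V\ni g$. Since $g(x)\in U(x)\cap V(x)$ for every
$x\in\supp\varphi$, this would contradict the claim.
\end{proof}

By a \emph{compact graph} in $Y\times X$ we mean a compact set containing
at most one pair $(y,x)$ for each $y$. Equivalently, it is the graph of a
continuous map from a compact subset of $Y$ to $X$. The relations
$\Gamma_\tau$ below, and the proof of their compactness, are modelled on
\cite[Proposition~3.1]{KaniaKakol2026} and on the proof of
\cite[Theorem~4.1]{KrupskiMarciszewski2017}.

\begin{proposition}\label{prop:graphs}
Let $X,Y$ be compacta and let $\Phi\colon C_p(X)\to C_p(Y)$ be continuous.
Put $\Phi_y(f)=\Phi(f)(y)$. Then
\[
               S_\Phi=\{(y,x)\in Y\times X:x\in\supp\Phi_y\}
\]
is a countable union of compact graphs.
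\end{proposition}

\begin{proof}
Fix a countable base of $X$. Let $\tau$ range over the countably many
choices of the following data: an integer $k\geqslant0$, pairwise disjoint
closures $Q_0,\ldots,Q_k$ of basic open sets, non-empty open intervals
$O^-,O^+,O_1,\ldots,O_k$ with rational ends, and rationals $a<b$. For
$\mathbf x=(x_0,\ldots,x_k)\in Q=Q_0\times\dots\times Q_k$, consider the
two boxes
\[
 U^\pm(\mathbf x)=\{f\in C_p(X):f(x_0)\in O^\pm,\
                    f(x_i)\in O_i\text{ for }1\leqslant i\leqslant k\}.
\]
Put
\[
 \begin{split}
 \Gamma_\tau&=\{(y,\mathbf x)\in Y\times Q:
     \Phi_y\leqslant a\text{ on }U^-(\mathbf x)\text{ and }
     \Phi_y\geqslant b\text{ on }U^+(\mathbf x)\},\\
 G_\tau&=\{(y,x_0):(y,\mathbf x)\in\Gamma_\tau\}.
 \end{split}
\]

For fixed $f$, each condition $f\in U^\pm(\mathbf x)$ is open in
$\mathbf x$, and each of the conditions $\Phi(f)(y)>a$ and $\Phi(f)(y)<b$
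is open in $y$. The complement of $\Gamma_\tau$ in $Y\times Q$ is therefore
open. Hence $\Gamma_\tau$ and $G_\tau$ are compact.

Suppose that $(y,\mathbf x),(y,\mathbf x')\in\Gamma_\tau$ and
$x_0\ne x_0'$. As the $Q_i$ are disjoint, there is $f\in C_p(X)$ with
$f(x_0)\in O^-$, $f(x_0')\in O^+$, and $f(x_i)=f(x_i')\in O_i$ for
$1\leqslant i\leqslant k$. Then $f\in U^-(\mathbf x)\cap U^+(\mathbf x')$,
so $b\leqslant\Phi_y(f)\leqslant a$, which is absurd. Thus $G_\tau$ is a
compact graph.

It remains to check that $S_\Phi=\bigcup_\tau G_\tau$. If
$(y,\mathbf x)\in\Gamma_\tau$, then $\Phi_y$ separates $U^-(\mathbf x)$ and
$U^+(\mathbf x)$. These boxes must clash, and can do so only at $x_0$.
Hence $(y,x_0)\in S_\Phi$. Conversely, suppose that $\Phi_y$ separates
boxes $U,V$ that clash only at $x_0$. Boxes are connected, so $\Phi_y(U)$
and $\Phi_y(V)$ are intervals. After interchanging $U$ and $V$ if
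necessary, we find rationals $a<b$ with $\Phi_y\leqslant a$ on $U$ and
$\Phi_y\geqslant b$ on $V$. Let $x_1,\ldots,x_k$ be the points $x\ne x_0$
with $U(x)\cap V(x)\ne\R$. Choose rational intervals $O^-\subseteq U(x_0)$,
$O^+\subseteq V(x_0)$, and $O_i\subseteq U(x_i)\cap V(x_i)$, and basic
neighbourhoods of $x_0,\ldots,x_k$ with disjoint closures. For these data,
$(y,x_0)\in G_\tau$.
\end{proof}

We return to the homeomorphism $h$. The next proposition is the counting
step of the proof.

\begin{proposition}\label{prop:classes}
There is an equivalence relation $\sim$ on $K\oplus L$ with the following
properties.
\begin{enumerate}
\item[(a)] It is the union of the graphs of countably many homeomorphisms
between compact subsets of $K\oplus L$.
\item[(b)] If $C$ is an equivalence class and $C\cap K$ is finite, then
$C\cap L$ is finite and
\[
                    \abs{C\cap K}=\abs{C\cap L}+nd
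\]
for some integer $d\geqslant0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $Z$ need not be a function space, we first embed it in one. Define
$\iota\colon Z\to C_p(K)$ by $\iota(z)=h^{-1}(0,z,\ldots,z)$. Then
$\iota(z_0)=0$, and $h_i\circ\iota$ is the identity of $Z$ for
$1\leqslant i\leqslant n$. Let $Y$ be the sum of $L$ and $n$ copies of $K$,
so that $C_p(Y)=C_p(L)\times C_p(K)^n$. Let $\kappa\colon Y\to K\oplus L$
be the natural map. Define continuous maps
\begin{align*}
 \lambda&\colon C_p(L)\times Z^n\to C_p(Y),&
 \lambda(g,z_1,\ldots,z_n)&=(g,\iota(z_1),\ldots,\iota(z_n)),\\
 \Psi&\colon C_p(Y)\to C_p(K),&
 \Psi(g,f_1,\ldots,f_n)&=h^{-1}(g,h_1(f_1),\ldots,h_n(f_n)),
\end{align*}
and put $\Phi=\lambda\circ h$. Then $\Phi(0)=0$, $\Psi(0)=0$, and
$h^{-1}=\Psi\circ\lambda$.

Consider the following relation on $K\oplus L$:
\[
 R=\{(\kappa(y),x):(y,x)\in S_\Phi\}\cup
   \{(x,\kappa(y)):(x,y)\in S_\Psi\}.
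\]
The map $\kappa$ is an embedding on each summand of $Y$, so
Proposition~\ref{prop:graphs} shows that $R$ is a countable union of
compact graphs. The diagonal is a compact graph, and so is any composition
of compact graphs. The reflexive and transitive closure $R^*$ of $R$ is
therefore a union of compact graphs $G_i$, $i\in\N$. Declare $u\sim v$ if
both $(u,v)$ and $(v,u)$ belong to $R^*$. This equivalence relation is the
union of the sets $G_i\cap G_j^{-1}$. Each of them is the graph of a
continuous injection with compact domain, which proves (a).

Call a set $A\subseteq K\oplus L$ \emph{stable} if $u\in A$ and
$(u,v)\in R$ imply $v\in A$. For such a set,
$\supp\Phi_y\subseteq A\cap K$ whenever $y\in\kappa^{-1}(A)$, and
$\supp\Psi_x\subseteq\kappa^{-1}(A)$ whenever $x\in A\cap K$.
Lemma~\ref{lem:support}, applied at the origin, gives
\begin{equation}\label{eq:filters}
 \Phi^{-1}(N)\in\cU_{A\cap K}\quad(N\in\cU_{\kappa^{-1}(A)}),\qquad
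 \Psi^{-1}(N)\in\cU_{\kappa^{-1}(A)}\quad(N\in\cU_{A\cap K}).
\end{equation}
Let $\cZ_A$ be the filter on $Z$ generated by the sets $\iota^{-1}(N)$ with
$N\in\cU_{A\cap K}$. It has a base of closed sets containing $z_0$. The
product filter $\cU_{A\cap L}\times\cZ_A^n$ is generated by the sets
$\lambda^{-1}(N)$ with $N\in\cU_{\kappa^{-1}(A)}$. Now
\[
 h^{-1}(\lambda^{-1}(N))=\Phi^{-1}(N)\quad(N\subseteq C_p(Y)),\qquad
 h(N)=\lambda^{-1}(\Psi^{-1}(N))\quad(N\subseteq C_p(K)).
\]
Together with \eqref{eq:filters}, these identities show that $h$ carries
$\cU_{A\cap K}$ onto $\cU_{A\cap L}\times\cZ_A^n$ for every stable $A$.

Let $C$ be a class with $C\cap K$ finite. Put
\[
 A=\{v:(u,v)\in R^*\text{ for some }u\in C\},\qquad D=A\setminus C.
\]
The set $A$ is stable and contains $C$. The set $D$ is stable too. Indeed,
if $v\in A$ and $(v,w)\in R$ for some $w\in C$, then also $(w,v)\in R^*$,
whence $v\in C$. Thus $h$ is an isomorphism of filtered spaces from
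$(C_p(K),\cU_{D\cap K},\cU_{A\cap K})$ onto
\[
       (C_p(L),\cU_{D\cap L},\cU_{A\cap L})\times(Z,\cZ_D,\cZ_A)^n.
\]
By Lemmas~\ref{lem:product} and~\ref{lem:count},
\[
 t^{\abs{C\cap K}}
 =\beta(C_p(L),\cU_{D\cap L},\cU_{A\cap L})\cdot\beta(Z,\cZ_D,\cZ_A)^n.
\]
Neither series on the right is zero. By Lemma~\ref{lem:count}, the set
$C\cap L$ is finite and the first series equals $t^{\abs{C\cap L}}$. Let
$d$ be the lowest degree occurring in $\beta(Z,\cZ_D,\cZ_A)$. Comparing the
lowest degrees on the two sides gives (b).
\end{proof}

It remains to pass from single classes to open subsets of $P$. This is
where Baire's theorem enters.

\begin{lemma}\label{lem:baire}
Suppose that $m=\mult(P,K)$ is finite. Let $U\subseteq P$ be non-empty and
open, and let $e_1,\ldots,e_l\colon U\to K\oplus L$ be embeddings. For
$p\in U$, let $E(p)$ be the union of the $\sim$-classes of
$e_1(p),\ldots,e_l(p)$. Then $\abs{E(p)\cap K}\leqslant m$ for some
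$p\in U$.
\end{lemma}

\begin{proof}
For each homeomorphism $\theta$ from Proposition~\ref{prop:classes}(a) and
each $i\leqslant l$, restrict $\theta\circ e_i$ to
$e_i^{-1}(\theta^{-1}(K))$. We obtain a countable family $\mathcal G$ of
embeddings of closed subsets of $U$ into $K$. The set $E(p)\cap K$ consists
of the values at $p$ of those members of $\mathcal G$ that are defined
there.

Fix a metric on $K$. For $g_0,\ldots,g_m\in\mathcal G$ and $s\in\N$,
consider the set of $p\in U$ at which $g_0,\ldots,g_m$ are all defined and
take values at mutual distances at least $1/s$. These countably many sets
are closed in $U$. If the conclusion fails, they cover $U$. As $U$ is
locally compact, one of them then contains a non-empty open set $U'$. After
shrinking $U'$, the corresponding images $g_0(U'),\ldots,g_m(U')$ are
pairwise disjoint. This gives $\mult(P,K)\geqslant m+1$, a contradiction.
\end{proof}

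\begin{proof}[Proof of Theorem~A]
In both parts we may assume that $m=\mult(P,K)$ is finite.

For (i), let $e_1,\ldots,e_l$ be embeddings of a non-empty open set
$U\subseteq P$ into $L$ with pairwise disjoint images. Take $p$ as in
Lemma~\ref{lem:baire}. Every class contained in $E(p)$ meets $K$ in a
finite set. Summing Proposition~\ref{prop:classes}(b) over these classes,
we get
\[
       l\leqslant\abs{E(p)\cap L}\leqslant\abs{E(p)\cap K}\leqslant m.
\]
Hence $\mult(P,L)\leqslant m$.

For (ii), recall that $L=\varnothing$. The case $m=0$ is trivial. Otherwise
choose embeddings $e_1,\ldots,e_m$ of a non-empty open set $U\subseteq P$
into $K$ with pairwise disjoint images, and take $p$ as in
Lemma~\ref{lem:baire}. The set $E(p)$ contains the $m$ distinct points
$e_i(p)$, so it has exactly $m$ elements. It is a disjoint union of
classes, and by Proposition~\ref{prop:classes}(b) the cardinality of each
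is a multiple of $n$. Thus $n$ divides $m$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
In both cases $\mult(K,K)=1$. For the dendrite this is
Lemma~\ref{lem:dendrite}. If $K$ is a Cook continuum, every non-empty open
set $U\subseteq K$ contains a non-degenerate continuum, by the boundary
bumping theorem \cite[Chapter~V]{Nadler1992}. Every embedding of $U$ into
$K$ fixes this continuum pointwise, so no two copies of $U$ in $K$ are
disjoint.

Let $K_m$ be the sum of $m$ copies of $K$, so that $C_p(K_m)=C_p(K)^m$.
Clearly $\mult(K,K_m)\geqslant m$. Given $m+1$ embeddings of a non-empty
open set $U\subseteq K$ into $K_m$, we can shrink $U$ so that each image
lies in one summand. Two images then lie in the same summand, and hence
intersect. Thus $\mult(K,K_m)=m$.

If $C_p(K)^m\cong Z^n$, then $n$ divides $m$ by Theorem~A(ii). Conversely,
if $n$ divides $m$, we can take $Z=C_p(K)^{m/n}$. Finally, Theorem~A(i),
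applied to $K_m$ and $K_{m+1}$ with $P=K$, shows that $C_p(K)^{m+1}$ is not
a factor of $C_p(K)^m$.
\end{proof}

\end{document}
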